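\documentclass[12pt]{amsart}
\usepackage{amssymb}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\CC}{{\mathbf C}}
\newcommand{\F}{{\mathbf F}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\Primes}{{\mathcal P}}
\newcommand{\bb}{{\mathfrak b}}
\newcommand{\dd}{{\mathfrak d}}
\newcommand{\sss}{{\mathfrak s}}
\newcommand{\nr}{{\operatorname{nr}}}
\newcommand{\PIC}{{\operatorname{\bf Pic}}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\isom}{\cong}

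\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem*{rems}{Remarks}

\begin{document}

\title[Points of odd degree on hyperelliptic curves]
{Points of odd degree on a positive proportion of hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 11G30; Secondary 11G10, 11E76, 14G12, 14H40}
\keywords{Hyperelliptic curve, index, Selmer group, Shafarevich-Tate group,
Cassels-Tate pairing, intersection of two quadrics}

\maketitle

\section{Introduction}

We show that in every genus a positive proportion of the hyperelliptic
curves over $\Q$ have a point of odd degree, granted that the $2$-primary
parts of the Shafarevich-Tate groups of their jacobians are finite.

Fix $g \ge 1$ and let $n=2g+2$.
A {\em form} will be a binary form
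$f=f_0x^n+f_1x^{n-1}y+\dots+f_ny^n$ with discriminant $\Delta(f)\ne0$.
It defines a smooth projective curve $C_f: z^2=f(x,y)$ of genus $g$,
with jacobian $J_f$.
Forms with integer coefficients are ordered by the height $\max_i|f_i|$.

\begin{theorem}
\label{main}
There is a set of integral forms, of positive lower density,
such that every $f$ in the set has the following properties.
\begin{itemize}
	\item[(1)] $C_f$ has a point over every completion of $\Q$.
	\item[(2)] $J_f(\Q)[2]=0$, and the $2$-Selmer group $\Sel_2(J_f)$
		has order~$2$.
	\item[(3)] $\Sha(J_f)[2^\infty]$ is divisible.
	\item[(4)] If $\Sha(J_f)[2^\infty]$ is finite, then $J_f(\Q)$ has
		rank~$1$, and $C_f$ has a closed point whose degree is odd
		and at most $g+1$.
\end{itemize}
\end{theorem}

\begin{rems}
\leavevmode
\begin{enumerate}
\item Bhargava, Gross and Wang~\cite{bgw} proved that a positive proportion
of the everywhere locally soluble curves $C_f$ have no point of odd degree.
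They also proved, extending~\cite{bhargavamost}, that the proportion with a
point of a fixed odd degree tends to $0$ as $g\to\infty$.
This leaves the question of whether almost all of the $C_f$ have index~2.
For $g=1$, Bhargava~\cite{bhargavacubics} showed that they do not.
For $g\ge2$ the question seems to have been open, even under the assumption
that $\Sha$ is finite.

\item The finiteness of $\Sha$ for all abelian varieties over number fields
has been announced in~\cite{openai}.
Given that result, Theorem~\ref{main} answers the question in every genus.
We have not examined the proof in~\cite{openai}, so we state finiteness as a
hypothesis in the two places where it is needed, namely part~(4) above and
Theorem~\ref{quadrics} below.
Everything else in this paper is unconditional.

\item Restrict a double cover $z^2=F(x_0,\dots,x_k)$, $\deg F=n$,
to a coordinate line.
Under the same hypothesis, it follows that for every $k \ge 1$
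a positive proportion of these varieties have a zero-cycle of degree~1.
The K3 surfaces of degree~2 are the case $(k,n)=(2,6)$.
\end{enumerate}
\end{rems}

There is a canonical class $c\in\HH^1(\Q,J_f[2])$ lifting the class of the
torsor $\PIC^1_{C_f}$; see Section~\ref{descent}.
We will obtain Theorem~\ref{main} by combining the results of Poonen and
Stoll~\cite{poonenstoll} on the Cassels-Tate pairing with the next theorem,
which also allows local conditions to be imposed.

\begin{theorem}
\label{selmer}
Let $S$ be a finite set of primes.
For $p\in S$, let $\Omega_p$ be a nonempty open set of forms over $\Z_p$
whose curves have $\Q_p$-points.
Let $\Omega_\infty$ be a nonempty open set of real forms, stable under
multiplication by positive numbers.
Then the integral forms $f$ with the following properties have positive
lower density.
\begin{itemize}
	\item[(1)] $f\in\Omega_v$ for all $v\in S\cup\{\infty\}$.
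	\item[(2)] $C_f(\Q_p)\ne\emptyset$ for every prime $p$.
	\item[(3)] The Galois group of $f$ is the symmetric group $S_n$.
	\item[(4)] $\Sel_2(J_f)\subseteq\{0,c\}$.
\end{itemize}
\end{theorem}

\begin{cor}
\label{rankzero}
For a set of integral forms $f$ of positive lower density, $J_f(\Q)$ is
finite, and $\Sha(J_f)[2^\infty]$ has order $2$ if $g$ is even
and order $1$ if $g$ is odd.
\end{cor}

The plan of shrinking a Selmer group until only the class of a given torsor
remains is due to Swinnerton-Dyer; see~\cite{swinnertondyer} and~\cite{hs}.
We shrink it by replacing $f$ with $df$, one prime factor of $d$ at a time,
in the manner of Mazur and Rubin~\cite{mazurrubin}.
(For twists in higher dimension see~\cite{yu} and~\cite{morgan}.)
In those works the primes come from the Chebotarev theorem and depend on the
variety being twisted, which gives no information about density when $f$ varies.
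Our main task is to show that a single finite set of primes
suffices for nearly all of the $f$ that we start from
(Proposition~\ref{detect}).

To do this we count pairs of symmetric matrices.
The passage from square classes to such pairs comes from
Wood~\cite{wood} and Bhargava and Gross~\cite{bhargavagross};
monic forms of even degree are treated by Shankar and Wang~\cite{shankarwang}.
For nonmonic forms one of our matrices has rank~1 modulo the leading
coefficient.
This feature appears in a parametrization of Swaminathan~\cite{swaminathan},
which was applied to averages of Selmer groups in~\cite{bss}.
We need no exact averages, and we prove the required bounds directly.

The same method of counting leads to a result on intersections of two quadrics.
Pairs of integral quadratic forms are ordered by the largest absolute value
of a coefficient.

\begin{theorem}
\label{quadrics}
Assume that $\Sha(J_f)[2^\infty]$ is finite for all integral forms $f$ of
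degree $2g+2$.
Then a set of pairs of integral quadratic forms in $2g+2$ variables,
of positive lower density, define smooth complete intersections in
$\PP^{2g+1}_\Q$ that contain a linear subspace $\PP^{g-1}_\Q$.
\end{theorem}

A smooth intersection of two quadrics in $\PP^5$ is rational over its ground
field exactly when it contains a line over that field~\cite{bw}.
So the case $g=2$ says that a positive proportion of these threefolds are
$\Q$-rational.

From now on $m=g+1=n/2$.
We write $f'$ for the derivative of $f(x,1)$, and $\Q_q^\nr$ for the maximal
unramified extension of $\Q_q$.
A class in $\HH^1(\Q_q,-)$ is {\em unramified} if it vanishes over $\Q_q^\nr$.
The parameter $X$ is a large real number.
Unless we say otherwise, the constants implied by $\ll$, $\gg$, $\asymp$ and
$O$ depend only on $n$ and on the local data fixed in Section~\ref{forms}.

\section{Square classes and small primes}
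\label{counting}

The goal of this section is Proposition~\ref{detect}.

\subsection{The forms to be twisted}
\label{forms}

Take $S$ and the $\Omega_v$ as in Theorem~\ref{selmer}.
Enlarge $S$ to contain every prime $p\le n^2$; at each new prime let
$\Omega_p$ consist of the forms for which $f_0$ is a nonzero square.
For $p\in S$ choose $f^{(p)}\in\Omega_p$ with $f^{(p)}_0\ne0$.
Choose a multiple $N$ of $8$, whose set of prime factors is $S$, such that for
each $p\in S$ the congruence
\begin{equation}
\label{congruence}
	f\equiv f^{(p)} \pmod{N\Z_p}
\end{equation}
implies $f\in\Omega_p$ and $v_p(f_0)=v_p(f_0^{(p)})$.
Let $a=\prod_{p\in S}p^{v_p(f_0^{(p)})}$.
Choose also a compact box $\mathcal R\subset\Omega_\infty$, with nonempty
interior, on which $f_0$ does not vanish.

Let $\FF(X)$ be the set of integral forms $f\in X\mathcal R$ that
satisfy~(\ref{congruence}) for all $p\in S$, have Galois group $S_n$,
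and satisfy $q^2\nmid\Delta(f)$ and $q^2\nmid f_0$ for all primes $q\notin S$.

\begin{lemma}
\label{manyforms}
We have $\#\FF(X)\gg X^{n+1}$.
\end{lemma}

\begin{proof}
The conditions at $q\notin S$ have positive $q$-adic density,
and this density is $1-O(q^{-2})$.
By the tail estimates of Bhargava, Shankar and Wang~\cite{bsw},
the upper density of the integral binary $n$-ic forms with $q^2\mid\Delta(f)$
for some prime $q>Z$ tends to $0$ as $Z\to\infty$.
The corresponding statement for $f_0$ is elementary.
Finally, the condition on the Galois group removes $o(X^{n+1})$ forms,
by Hilbert's irreducibility theorem.
\end{proof}

For $f\in\FF(X)$, let $L=\Q(\theta)$ be the field generated by a root $\theta$
of $f(x,1)$, with ring of integers $\OO$ and different $\dd$.
Put
	$$\tau=a\theta,\qquad b=|f_0|/a,\qquad \bb=(\OO+\tau\OO)^{-1}.$$
Then $b$ is a squarefree integer prime to $S$, we have $b\asymp X$,
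and all complex conjugates of $\tau$ are $O(1)$.

\begin{lemma}
\label{ideals}
\leavevmode
\begin{enumerate}
	\item For each prime $q\notin S$ there is $x_0\in\Z$ with
		$q\nmid f(x_0,1)$, and $(\theta-x_0)^{-1}$ then generates $\bb$
		at the primes above $q$.
	\item The ideal $\bb$ has norm $b$.
	\item The ideal $f'(\theta)^{-1}\dd$ has even valuation at every prime
		not above $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $f_0\theta\in\OO$, the ideal $\bb$ is prime to $S$.
Let $q\notin S$.
We have $q>n$ and $f\not\equiv0\pmod q$, so $x_0$ exists.
The number $\beta=(\theta-x_0)^{-1}$ is a root of
$\tilde f(u)=u^nf(x_0+u^{-1},1)$, which has leading coefficient $f(x_0,1)$,
constant term $f_0$ and discriminant $\Delta(f)$.
Thus $\beta$ is integral above $q$, and its norm has the same $q$-adic
valuation as $b$.
As $\theta=x_0+\beta^{-1}$, this proves (1) and~(2).
Because $q^2\nmid\Delta(f)$, we have $\OO\otimes\Z_q=\Z_q[\beta]$.
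Above $q$ the different is therefore generated by
$\tilde f'(\beta)=-\beta^{n-2}f'(\theta)$, and $n-2$ is even.
\end{proof}

Let $\Sigma(f)$ be the group of classes in $L^\ast/\Q^\ast L^{\ast2}$ that have
a representative of even valuation at every prime not above $S$.
Call a prime $p\notin S$ {\em useful} for $f$ if $p\nmid f_0\Delta(f)$ and the
irreducible factors of $f$ modulo $p$ have degrees $1$, $1$, $n-2$.
In that case there are two embeddings $L\to\Q_p$.
Say that $p$ {\em detects} the class of $\delta\in L^\ast$ if $p$ is useful
and the product $\delta_1\delta_2$ of the two images of $\delta$ is not a
square in $\Q_p$.
This depends only on $\delta$ modulo $\Q^\ast L^{\ast2}$.

\begin{prop}
\label{detect}
For each $\epsilon>0$ there is an integer $k$ with the following property.
If $\Primes$ is any set of $k$ primes outside $S$, and $X$ is sufficiently
large in terms of $\epsilon$ and $\Primes$, then for all but at most
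$\epsilon X^{n+1}$ forms $f\in\FF(X)$, every nontrivial element of $\Sigma(f)$
is detected by a prime in $\Primes$.
\end{prop}

\subsection{Lattices and Gram matrices}
\label{lattices}

Consider a triple $(f,\alpha,V)$ with $f\in\FF(X)$, $\alpha\in L^\ast$,
and $V$ a fractional ideal of $L$.
For $u,v\in L$ define
	$$A(u,v)=\Tr(\alpha uv),\qquad B(u,v)=\Tr(\alpha\tau uv),\qquad
	\|u\|^2=\sum_{\sigma:L\to\CC}|\sigma\alpha|\,|\sigma u|^2.$$
Then $\|\tau u\|\ll\|u\|$, and the Cauchy-Schwarz inequality gives
$|A(u,v)|\le\|u\|\|v\|$.
The covolume of $V$ for this euclidean norm is $|\det A|^{1/2}$,
where the determinant is taken in a $\Z$-basis of $V$.
Let $\lambda_1\le\dots\le\lambda_n$ be the successive minima of $V$,
each rounded down to a power of~2.
We call $\lambda=(\lambda_i)$ the {\em shape} of the triple.
By Minkowski's second theorem,
\begin{equation}
\label{minkowski}
	\lambda_1\cdots\lambda_n\asymp|\det A|^{1/2}.
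\end{equation}
Moreover $V$ has a basis $e_1,\dots,e_n$ with $\|e_i\|\ll\lambda_i$
\cite[Ch.~V and VIII]{cassels}.
We use the letters $A$ and $B$ also for the Gram matrices in such a basis.
Their entries satisfy
\begin{equation}
\label{entries}
	|A_{ij}|\ll\lambda_i\lambda_j,\qquad |B_{ij}|\ll\lambda_i\lambda_j.
\end{equation}
The {\em neighbors} of $(e_i)$ are the bases
	$$e_j'=e_j+\sum_{i<j}u_{ij}e_i,\qquad
	u_{ij}\in\Z,\quad |u_{ij}|\le\lambda_j/\lambda_i.$$
They too satisfy~(\ref{entries}), and their number is at least
	$$\Pi(\lambda):=\prod_{i<j}\lambda_j/\lambda_i.$$
Counting over all neighbors will take the place of the averaging over
fundamental domains used in~\cite{bhargavagross} and~\cite{shankarwang}.

\begin{lemma}
\label{recover}
Suppose that two triples $(f,\alpha,V)$ and $(\hat f,\hat\alpha,\hat V)$,
with bases $(e_i)$ and $(\hat e_i)$, give the same pair of Gram matrices.
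Then $f=\hat f$, and there is $\gamma\in L^\ast$ such that
$\alpha=\hat\alpha\gamma^2$ and $\hat e_i=\gamma e_i$ for all $i$.
\end{lemma}

\begin{proof}
The matrix of $\tau$ is $A^{-1}B$.
Its characteristic polynomial determines $f/f_0$, and also $b$,
by Lemma~\ref{ideals}(2).
The sign of $f_0$ is constant on $\mathcal R$, so $f=\hat f$.
The linear map $e_i\mapsto\hat e_i$ commutes with $\tau$, so it is
multiplication by some $\gamma\in L^\ast$.
Equality of the first Gram matrices now gives $\alpha=\hat\alpha\gamma^2$.
\end{proof}

For the rest of Section~\ref{counting}, a {\em pair} means a form $f\in\FF(X)$
together with a nontrivial element of $\Sigma(f)$.
We attach one triple to each pair, as follows.
Choose a representative $\delta$ of even valuation outside $S$,
and let $\alpha=\delta/f'(\theta)$.
By Lemma~\ref{ideals}(3) we can write
	$$\alpha\dd=\sss V^{-2},$$
where $\sss$ is a product of distinct primes above $S$; this defines $V$.
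The lattice dual to $V$ with respect to $A$ is $\sss^{-1}V$.
So $A$ is integral, and $|\det A|$ is the norm of $\sss$,
which is $O(1)$ and has all its prime factors in $S$.
Since $A$ is nondegenerate, its upper left $i\times(n+1-i)$ block is nonzero,
and therefore $\lambda_i\lambda_{n+1-i}\gg1$.
Comparing with~(\ref{minkowski}), we find
\begin{equation}
\label{symmetry}
	\lambda_i\lambda_{n+1-i}\asymp1\qquad(1\le i\le n).
\end{equation}

The group $(V+\tau V)/V=\bb^{-1}V/V$ has order $b$.
Hence $b\tau$ preserves $V$, and its image in $V/bV$ has order $b$.
As $A$ is invertible modulo $b$, the symmetric matrix
	$$M:=bB$$
is integral and has rank exactly~1 modulo each prime dividing $b$.
In particular,
\begin{equation}
\label{minors}
	M_{11}M_{ij}\equiv M_{1i}M_{1j}\pmod b\qquad\text{for all $i,j$.}
\end{equation}

\subsection{Lattices with a short vector}

We show here that few pairs have $\lambda_1$ small.
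The first step is to choose the basis well.

\begin{lemma}
\label{goodbasis}
For each pair, the basis $(e_i)$ can be chosen so that $M_{11}\ne0$.
If in addition $\lambda_m$ is less than a suitable positive constant, then
at least one third of the neighbors of this basis satisfy
$M_{11}M_{mm}\ne M_{1m}^2$.
\end{lemma}

\begin{proof}
Since $b>1$, there is a least index $k$ with $\tau e_k\notin V$.
Let $i<k$.
The vectors $\tau e_1,\dots,\tau e_i$ lie in $V$ and have norm $O(\lambda_i)$.
They are not all in the span of $e_1,\dots,e_i$, because $f$ is irreducible.
Hence $\lambda_{i+1}\ll\lambda_i$.
It follows that $\lambda_k\ll\lambda_1$, so we may exchange $e_1$ and $e_k$.
The first row of $M$ is then nonzero modulo $b$.
By~(\ref{minors}) with $i=j$, and since $b$ is squarefree,
$M_{11}\not\equiv0\pmod b$.

Let $W$ be the $\Q$-span of $e_1,\dots,e_m$.
If $\lambda_m$ is small, then $A$ vanishes on $W$ by~(\ref{entries}),
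so $W$ is its own orthogonal complement for $A$.
We claim that $B|_W$ has rank at least~2.
If not, its radical $U$ has codimension at most $1$ in $W$,
and $\tau U\subseteq W$.
Put $W_0=W$ and $W_{j+1}=\{u\in W_j:\tau^ju\in U\}$.
By induction, $\dim W_j\ge m-j$, and $u,\tau u,\dots,\tau^ju\in W$ for
$u\in W_j$.
A nonzero $u\in W_{m-1}$ therefore satisfies $\Tr(\alpha u^2\theta^j)=0$ for
$0\le j\le n-2$.
By Euler's formulas, the elements of $L$ orthogonal to
$1,\theta,\dots,\theta^{n-2}$ under the trace form are the rational multiples
of $1/f'(\theta)$.
So $\delta u^2\in\Q^\ast$, whereas the class of $\delta$ is nontrivial.
This proves the claim.

Consequently the quadratic form $w\mapsto B(e_1,e_1)B(w,w)-B(e_1,w)^2$ is not
identically zero on $W$.
Its value at $e_m'$ is then a nonzero polynomial of degree at most $2$ in the
$u_{im}$.
Each $u_{im}$ takes at least $3$ values, so by the Schwartz-Zippel bound this
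polynomial vanishes for at most two thirds of the neighbors.
\end{proof}

\begin{lemma}
\label{quadriccount}
Suppose $0<Y\ll X$.
The number of integer vectors $(b,x,y,z)$ with $b\asymp X$, $x\ne0$ and
$|x|,|y|,|z|\le Y$, such that $xz-y^2$ is a nonzero multiple of $b$,
is $O(Y^3)$.
\end{lemma}

\begin{proof}
Write $xz-y^2=bk$, so that $1\le|k|\le K$ for some $K\ll Y^2/X$.
It is enough to count the vectors $(k,x,y,z)$.
Fix $x$ and $k$, let $h=\gcd(x,k)$, and write $|x|=hx_1$ and $|k|=hk_1$.
As $h\mid y^2$, the integer $y$ is a multiple of a fixed integer between
$h^{1/2}$ and $h$.
Since $h\le Y$, there are $O(Yh^{-1/2})$ choices for $y$.
Given $y$, the integer $z$ lies in one residue class modulo $k_1$,
and in an interval of length
	$$\ll\min(Y,\,Xk_1/x_1)\le(XYk_1/x_1)^{1/2}.$$
Because $x_1k_1\ll Y^2\ll XY$, this leaves $O((XY/x_1k_1)^{1/2})$ choices
for $z$.
The total is
	$$\ll\sum_{h\ge1}\ \sum_{x_1\le Y/h}\ \sum_{k_1\le K/h}
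	\frac{Y(XY)^{1/2}}{(hx_1k_1)^{1/2}}
	\ll Y^2(XK)^{1/2}\sum_{h\ge1}h^{-3/2}\ll Y^3. \qedhere$$
\end{proof}

\begin{lemma}
\label{cusp}
For $0<\eta<1$, the number of pairs with $\lambda_1<\eta$ is
$O(\eta^{1/3}X^{n+1})$.
\end{lemma}

\begin{proof}
Let $\NN(\lambda)$ be the number of pairs of shape $\lambda$.
By~(\ref{symmetry}), there are $O(j^n)$ shapes with $\lambda_1=2^{-j}$, for
$j\ge1$.
So it suffices to prove that
\begin{equation}
\label{shapebound}
	\NN(\lambda)\ll\lambda_1^{1/2}X^{n+1}.
\end{equation}
For each pair of shape $\lambda$ take a basis as in Lemma~\ref{goodbasis}.
If $\lambda_m$ is small in the sense of that lemma, retain the neighbors with
$M_{11}M_{mm}\ne M_{1m}^2$; otherwise retain all neighbors.
By Lemma~\ref{recover}, a given $(b,A,M)$ arises from at most one pair and at
most two bases.
Hence $\NN(\lambda)\Pi(\lambda)$ is at most a constant times the number of
$(b,A,M)$ that arise.

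Put $Q=\prod_{i\le j}\max(1,\lambda_i\lambda_j)$.
There are $O(Q)$ choices for $A$.
Fix $(b,x,y)=(b,M_{11},M_{1m})$, and let $r=\gcd(b,x)$.
By~(\ref{minors}), $r$ divides the whole first row of $M$.
Also $r\le|x|\ll X\lambda_1^2$, since $x\ne0$.
So each $M_{1j}$ can take $O(X\lambda_1\lambda_j/r)$ values.
As $\lambda_1\cdots\lambda_n\asymp1$, the first row can be completed in
	$$\ll(X/r)^{n-2}\lambda_1^{n-3}\lambda_m^{-1}$$
ways.
The first row determines $M$ modulo $b/r$, again by~(\ref{minors}).
Modulo a prime $q\mid r$, the remaining block is one of the $q^{n-1}-1$
symmetric matrices of size $n-1$ and rank~1.
This leaves at most $r^{n-1}$ choices for $M$ modulo $b$, and each has $O(Q)$
lifts compatible with~(\ref{entries}).
Next, (\ref{symmetry}) gives
	$$\Pi(\lambda)=\prod_{i,j}\max(1,\lambda_j/\lambda_i)
	\asymp\prod_{i,j}\max(1,\lambda_i\lambda_j)
	\asymp Q^2(\lambda_1\cdots\lambda_m)^2
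	\ge Q^2\lambda_1^{n-2}\lambda_m^2,$$
where the products run over all ordered pairs of indices.
Altogether,
\begin{equation}
\label{triplesum}
	\NN(\lambda)\ll X^{n-2}\lambda_1^{-1}\lambda_m^{-3}
	\sum_{(b,x,y)}\gcd(b,x),
\end{equation}
the sum being over the $(b,x,y)$ that arise.

The number of terms with $\gcd(b,x)=r$ is
$O(X^3\lambda_1^3\lambda_mr^{-3})$.
Summing over $r$ gives $\NN(\lambda)\ll(\lambda_1/\lambda_m)^2X^{n+1}$,
which implies~(\ref{shapebound}) unless $\lambda_m$ is small.
If $\lambda_m$ is small, apply Lemma~\ref{quadriccount} with $z=M_{mm}$ and
$Y\asymp X\lambda_m^2$.
It shows that the sum has $O(X^3\lambda_m^6)$ terms in all.
Separate the terms according to whether $r\le Z$ or $r>Z$, where
$Z=\lambda_1^{3/2}\lambda_m^{-5/2}$.
The sum is then
	$$\ll X^3\left(Z\lambda_m^6+Z^{-1}\lambda_1^3\lambda_m\right)
	\ll X^3\lambda_1^{3/2}\lambda_m^{7/2}.$$
Now~(\ref{triplesum}) gives
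$\NN(\lambda)\ll(\lambda_1\lambda_m)^{1/2}X^{n+1}$,
and~(\ref{shapebound}) follows.
\end{proof}

\subsection{Matrices of rank one}

Let $\nu=n(n+1)/2$, and identify symmetric $n\times n$ matrices with vectors
of length $\nu$.

\begin{lemma}
\label{equidistribution}
Fix positive integers $R$ and $P$, and a symmetric matrix modulo $P$.
Let $b\to\infty$ through odd squarefree integers prime to $P$.
Then there are at most $(1+o(1))(2R/P)^\nu b^n$ integral symmetric matrices
$M$ in the given class modulo $P$ that have all $|M_{ij}|\le Rb$ and have
rank~$1$ modulo every prime dividing $b$.
\end{lemma}

\begin{proof}
Let $\mathcal M_b$ be the set of symmetric matrices modulo $b$ that satisfy
the rank condition.
We first check that $b^{-1}\mathcal M_b$ becomes equidistributed in
$(\R/\Z)^\nu$.
For a prime $q$, the $q^n-1$ elements of $\mathcal M_q$ are the matrices
$t\,vv^{\mathsf T}$, where $t\in\F_q^\ast$ and $v$ runs through
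representatives of $\PP^{n-1}(\F_q)$.
Let $\ell$ be a nonzero integral linear form in $\nu$ variables,
let $q$ be an odd prime with $\ell\not\equiv0\pmod q$,
and let $\psi$ be a nontrivial character of $\F_q$.
Then
	$$\sum_{M\in\mathcal M_q}\psi(\ell(M))=qZ-\frac{q^n-1}{q-1},$$
where $Z$ is the number of projective zeros of the nonzero quadratic form
$\ell(vv^{\mathsf T})$.
Since $0\le Z\le(2q^{n-1}-1)/(q-1)$, the mean value of $\psi(\ell(M))$ has
absolute value at most $1/(q-1)$.
By the Chinese remainder theorem, the mean value of $e^{2\pi i\ell(M)/b}$ on
$\mathcal M_b$ is $O_\ell(1/\varphi(b))$.
Weyl's criterion gives the equidistribution.

Now represent the given class by $bM_1$, where the entries of $M_1$ are
integers in $[0,P)$, and write $M=bM_1+PM'$.
The conditions on $M$ say that $M'$ reduces to an element of $\mathcal M_b$,
and that $M'/b$ lies in the box $P^{-1}([-R,R]^\nu-M_1)$.
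This is one of finitely many boxes of volume $(2R/P)^\nu$,
and $\#\mathcal M_b\le b^n$.
\end{proof}

\subsection{Sieving the remaining lattices}

Let $p$ be an odd prime, and let $A$ be an invertible symmetric $n\times n$
matrix over $\F_p$.
Call a symmetric matrix $B$ over $\F_p$ {\em detecting} for $A$ if the
following two conditions hold.
First, the characteristic polynomial $\phi$ of $A^{-1}B$ is separable, with
irreducible factors of degrees $1$, $1$, $n-2$.
Second,
\begin{equation}
\label{symbol}
	A(u_1,u_1)\,A(u_2,u_2)\,\phi'(t_1)\,\phi'(t_2)
\end{equation}
is a nonsquare, where $u_1,u_2\in\F_p^n$ are eigenvectors for the two
eigenvalues $t_1,t_2\in\F_p$.

\begin{lemma}
\label{modp}
\leavevmode
\begin{enumerate}
	\item Let $A$ and $B$ be the Gram matrices of a pair, and let
		$p\notin S$ be a prime not dividing $b$.
		If $B$ is detecting for $A$ modulo $p$, then $p$ detects the
		class of $\delta$.
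	\item There is a constant $\kappa \in (0,1)$, depending only on $n$, such
		that for all $p$ and $A$ at least $\kappa p^\nu$ matrices are
		detecting.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The condition on $\phi$ shows that $p$ is useful for $f$.
The module $V\otimes\Z_p$ splits orthogonally according to the three primes
above $p$, and $u_1,u_2$ lift to generators of the two summands of rank~1.
So $A(u_i,u_i)$ gives the square class of the image $\alpha_i$ of $\alpha$
in $\Q_p$.
Now $\delta=\alpha f'(\theta)$, and the derivative at $\tau$ of the minimal
polynomial of $\tau$ is a rational multiple of $f'(\theta)$.
Hence~(\ref{symbol}) gives the square class of $\delta_1\delta_2$.

(2) There are $\gg p^n$ monic polynomials $\phi$ of the required type.
Fix one, and let
$E=\F_p[x]/(\phi)=\F_p\times\F_p\times\F_{p^{n-2}}$.
Choose $\alpha_1,\alpha_2\in\F_p^\ast$ so that
$\alpha_1\alpha_2\phi'(t_1)\phi'(t_2)$ is a nonsquare.
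Since the norm map of a finite field is surjective, we can extend this to
$\alpha=(\alpha_1,\alpha_2,\alpha_3)\in E^\ast$ in such a way that the form
$\Tr(\alpha uv)$ on $E$ has the same discriminant as $A$.
The two forms are then isometric.
The number of isometries between them is the order of the orthogonal group
of $A$, which is $\gg p^{n(n-1)/2}$.
Each isometry carries $\Tr(\alpha xuv)$ to a detecting $B$ with polynomial
$\phi$.
Two isometries give the same $B$ only if they differ by one of the $8$ square
roots of $1$ in $E$.
Since $n+n(n-1)/2=\nu$, we are done.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{detect}]
By Lemma~\ref{cusp} we can fix $\eta$ so that at most $\epsilon X^{n+1}/2$
pairs have $\lambda_1<\eta$.
For the other pairs, (\ref{entries}) and~(\ref{symmetry}) bound the entries
of $A$ and $B$ by an integer $R$ that is independent of $X$ and $\Primes$.
Consider those whose class is detected by no prime in $\Primes$.
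By Lemma~\ref{recover} it is enough to count their $(b,A,M)$.

There are at most $(2R+1)^\nu$ choices for $A$.
Fix $A$ and $b$, and let $P$ be the product of the primes in $\Primes$ that do
not divide $b$.
By Lemma~\ref{modp}, $M$ lies in one of at most
$P^\nu\prod_{p\mid P}(1-\kappa)$ classes modulo $P$.
By Lemma~\ref{equidistribution}, if $X$ is large then there are at most
$2(2R)^\nu b^n\prod_{p\mid P}(1-\kappa)$ choices for $M$.
Expanding the product shows that for any $Z>0$,
	$$\sum_{1\le b\le Z}\ \prod_{p\in\Primes}
	\left(1-\kappa+\kappa\,{\mathbf 1}_{p\mid b}\right)
	\le Z\prod_{p\in\Primes}\left(1-\kappa+\frac{\kappa}{p}\right)
	\le Z(1-\kappa/2)^k.$$
The number of pairs in question is therefore
$O(R^{2\nu}(1-\kappa/2)^kX^{n+1})$.
This is at most $\epsilon X^{n+1}/2$ once $k$ is large enough.
\end{proof}

\section{Jacobians with minimal Selmer group}

Here we prove Theorem~\ref{selmer}, and then deduce Theorem~\ref{main}
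and Corollary~\ref{rankzero}.

\subsection{Review of 2-descent}
\label{descent}

A reference for this subsection is~\cite{poonenschaefer}.
Let $f$ be a form with $f_0\ne0$ over a field $K$ of characteristic zero,
let $J=J_f$, and let $L=K[x]/(f(x,1))$.
Let $E$ be the Galois module of subsets of the set of roots,
with symmetric difference as addition.
It contains $\mu_2$, generated by the full set, and the submodule $E^0$ of
subsets of even size.
Then $J[2]=E^0/\mu_2$, and the Weil pairing is
$(U,U')\mapsto(-1)^{\#(U\cap U')}$.
The subsets of odd size, taken modulo complementation, form a torsor under
$J[2]$.
We define $c\in\HH^1(K,J[2])$ to be its class.
To an odd subset we may associate the sum of the corresponding Weierstrass
points, reduced to degree~1 by subtracting fibers of $C_f\to\PP^1$.
This shows that $c$ maps to the class of $\PIC^1_{C_f}$ in $\HH^1(K,J)$.
Neither $J[2]$, nor the Weil pairing, nor $c$ changes when $f$ is replaced
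by $df$ with $d\in K^\ast$.

We have $\HH^1(K,E)=L^\ast/L^{\ast2}$, and there are exact sequences
\begin{gather*}
	\Z/2 \xrightarrow{\ 1\mapsto c\ } \HH^1(K,J[2])
		\longrightarrow \HH^1(K,E/\mu_2), \\
	1\longrightarrow L^\ast/K^\ast L^{\ast2}\longrightarrow\HH^1(K,E/\mu_2)
		\longrightarrow\Br(K)[2],
\end{gather*}
compatible with extension of $K$.
The composite $\HH^1(K,J[2])\to\Br(K)[2]$ is $\xi\mapsto c\cup\xi$.
Indeed, it is the coboundary of $0\to\mu_2\to E^0\to J[2]\to0$, and the
retractions $E^0\to\mu_2$ are the maps $U\mapsto(-1)^{\#(U\cap U')}$ with
$\#U'$ odd, so the class of this extension is $c$.
Thus each $\xi$ with $c\cup\xi=0$ defines a class
$\delta(\xi)\in L^\ast/K^\ast L^{\ast2}$, which is trivial if and only if
$\xi\in\{0,c\}$.

For $K=\Q_v$, let $\mathcal K_v(f)\subseteq\HH^1(\Q_v,J[2])$ be the image of
$J_f(\Q_v)/2J_f(\Q_v)$.
By Tate local duality, $\mathcal K_v(f)$ is its own annihilator under cup
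product \cite[I.3]{milne}.
For a form over $\Q$, the group $\Sel_2(J_f)$ consists of the classes whose
localizations lie in all the $\mathcal K_v(f)$.

\subsection{The local conditions}

\begin{lemma}
\label{local}
Let $q>n^2$ be a prime, and let $f$ be a form over $\Z_q$ with
$q^2\nmid\Delta(f)$.
\begin{enumerate}
	\item $C_f(\Q_q)\ne\emptyset$.
	\item $J_f(\Q_q^\nr)$ is $2$-divisible, and $\mathcal K_q(f)$ is the
		group of unramified classes.
	\item If $q\nmid\Delta(f)$, then $\mathcal K_q(qf)$ contains no nonzero
		unramified class.
\end{enumerate}
\end{lemma}

\begin{proof}
The equation $z^2=f(x,y)$ defines a regular proper model over $\Z_q$.
Its special fiber is geometrically integral, and is smooth apart from at most
one node.
By the Weil bound on its normalization, this fiber has at least
$q-1-2g\sqrt q>0$ smooth $\F_q$-points.
Hensel's Lemma gives~(1).

By~\cite[9.5/1]{blr}, the N\'eron model of $J_f$ has connected special fiber.
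Multiplication by $2$ on it is thus \'etale and surjective,
so $J_f(\Q_q^\nr)$ is $2$-divisible.
Hence $\mathcal K_q(f)$ consists of unramified classes.
Since $\mathcal K_q(f)$ and the group of unramified classes both have order
$\#J_f(\Q_q)[2]$, this proves~(2).

In~(3), inertia acts on the $2$-adic Tate module of $J_{qf}$ through a
nontrivial character with values $\pm1$.
So $J_{qf}(\Q_q^\nr)$ has no point of order~4.
As $q$ is odd, each class in $J_{qf}(\Q_q)/2J_{qf}(\Q_q)$ is represented by a
point of $2$-power order, and hence by a point of order at most~2.
If its image in $\mathcal K_q(qf)$ is unramified, this point is divisible by
$2$ over $\Q_q^\nr$, so it is zero.
\end{proof}

\begin{lemma}
\label{selmertosigma}
Let $f\in\FF(X)$, and let $\xi\in\Sel_2(J_f)$ with $\xi\notin\{0,c\}$.
Then $\delta(\xi)$ is defined and is a nontrivial element of $\Sigma(f)$.
If $p$ detects $\delta(\xi)$, then the localization $\xi_p$ is nonzero.
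\end{lemma}

\begin{proof}
The curve $C_f$ has a $\Q_q$-point for every prime $q$, by the choice of the
$\Omega_q$ and Lemma~\ref{local}(1).
So $c_q\in\mathcal K_q(f)$, and $c\cup\xi$ vanishes at all finite places.
By the reciprocity law for $\Br(\Q)$ it is zero.
Thus $\delta(\xi)$ is defined, and it is nontrivial.

Let $\delta\in L^\ast$ represent it.
For $q\notin S$ the class $\xi_q$ is unramified, so over $\Q_q^\nr$ the element
$\delta$ becomes a scalar times a square.
Hence either $\delta$ or $q\delta$ has even valuation at all primes above $q$,
and for almost all $q$ the first alternative holds.
Multiplying $\delta$ by finitely many primes, we see that
$\delta(\xi)\in\Sigma(f)$.
Finally, if $p$ is useful and $\xi_p=0$, then $\delta$ is a scalar times a
square over $\Q_p$, so $\delta_1\delta_2$ is a square.
\end{proof}

\subsection{Twisting by a bounded integer}
\label{twisting}

By Lemma~\ref{manyforms} there is $\epsilon>0$ with
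$\#\FF(X)\ge2\epsilon X^{n+1}$ for large $X$.
Take $k$ as in Proposition~\ref{detect}.
Choose primes $p_1,\dots,p_k$ in turn, with
$p_i\equiv1\pmod{Np_1\cdots p_{i-1}}$, and let $\Primes=\{p_1,\dots,p_k\}$.
By quadratic reciprocity, each $p\in\Primes$ is a square in $\R$ and in $\Q_q$
for every $q\in S\cup\Primes$ other than $p$.

\begin{lemma}
\label{onestep}
Let $f\in\FF(X)$, let $d$ be a product of distinct primes in $\Primes$,
and let $p\in\Primes$ be useful for $f$, with $p\nmid d$.
Suppose that some $\xi\in\Sel_2(J_{df})$ has $\xi_p\ne0$.
Then
	$$\Sel_2(J_{pdf})\subseteq\{\xi'\in\Sel_2(J_{df}):\xi'_p=0\}.$$
\end{lemma}

\begin{proof}
We have $\mathcal K_v(pdf)=\mathcal K_v(df)$ for all $v\ne p$.
For $v\in S\cup\Primes\cup\{\infty\}$ this is because $p$ is a local square,
and for the other $v$ it follows from Lemma~\ref{local}(2).

Frobenius at $p$ fixes two roots of $f$ and permutes the others cyclically.
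It cannot send a subset to its complement, so the only nonzero element of
$E^0/\mu_2$ that it fixes is the class of the two fixed roots.
Therefore $\mathcal K_p(df)$ has order~2, and is generated by $\xi_p$.

Let $\xi'\in\Sel_2(J_{pdf})$.
The class $\xi\cup\xi'$ vanishes at every $v\ne p$, and hence also at $p$.
So $\xi'_p$ annihilates $\mathcal K_p(df)$.
It therefore lies in $\mathcal K_p(df)$, and is unramified.
By Lemma~\ref{local}(3), applied to $df$, we get $\xi'_p=0$.
In particular $\xi'$ satisfies all the local conditions for $J_{df}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{selmer}]
Let $\FF'(X)$ be the set of $f\in\FF(X)$ such that every nontrivial element of
$\Sigma(f)$ is detected by a prime in $\Primes$.
Then $\#\FF'(X)\ge\epsilon X^{n+1}$ for large $X$.

Fix $f\in\FF'(X)$.
Consider the divisors $d$ of $p_1\cdots p_k$ such that $\Sel_2(J_{df})$ is
contained in $\Sel_2(J_f)$ and localizes to zero at each prime dividing $d$.
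One such divisor is $1$; let $d=d(f)$ be the largest.
Suppose that $\xi\in\Sel_2(J_{df})$ and $\xi\notin\{0,c\}$.
By Lemma~\ref{selmertosigma}, there is a useful $p\in\Primes$ with
$\xi_p\ne0$, and necessarily $p\nmid d$.
Lemma~\ref{onestep} shows that $pd$ is another such divisor,
contrary to the choice of $d$.
Hence $df$ has property~(4).

Since $d>0$ and $d\equiv1\pmod N$, the form $df$ has property~(1).
Property~(3) is inherited from $f$.
Property~(2) holds at the primes of $S$ by~(1), at the primes dividing $d$
because $f$ has a root there, and elsewhere by Lemma~\ref{local}(1).
(To justify the second case we should, and do, restrict the divisors $d$ above
to products of primes that are useful for $f$; the argument is unchanged,
since the prime $p$ it produces is useful.)
Finally, the forms $d(f)f$ have height $O(p_1\cdots p_kX)$, and each arises
from at most $2^k$ forms $f$.
As $\Primes$ does not depend on $X$, they have positive lower density.
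\end{proof}

\subsection{The Cassels-Tate pairing}
\label{pairing}

A place $v$ is {\em deficient} for a curve of genus $g$ over $\Q$ if the curve
has no $\Q_v$-rational divisor of degree $g-1$.
The following is contained in Theorem~8 and Corollaries~9 and~12
of~\cite{poonenstoll}.

\begin{lemma}
\label{ps}
Let $J$ be the jacobian of a smooth projective geometrically integral curve
over $\Q$, and write $\Sha(J)[2^\infty]\isom(\Q_2/\Z_2)^s\times G$ with $G$
finite.
If the number of deficient places is even, then $G\isom T\times T$ for some
group $T$.
If it is odd, then $G\isom\Z/2\times T\times T$ for some $T$.
\end{lemma}

Let $f$ be one of the forms given by Theorem~\ref{selmer}.
The group $S_n$ preserves no partition of the roots into two nonempty parts.
So $J_f(\Q)[2]=0$ and $c\ne0$.
In the notation of Lemma~\ref{ps},
\begin{equation}
\label{dimension}
	\rank J_f(\Q)+s+\dim G[2]=\dim\Sel_2(J_f)\le1.
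\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Theorem~\ref{selmer} with $\Omega_\infty$ the set of real forms with
$f_0>0$.
Then (1) holds.
It follows that $c\in\Sel_2(J_f)$, which gives~(2).
No place is deficient, so $\dim G[2]$ is even.
By~(\ref{dimension}), $G=0$ and $\rank J_f(\Q)+s=1$.
This proves~(3).

Suppose that $\Sha(J_f)[2^\infty]$ is finite.
Then it is zero, and the rank is~1.
The class of $\PIC^1_{C_f}$ is the image of $c$, so it lies in
$\Sha(J_f)[2]=0$.
Thus $C_f$ has a Galois-stable divisor class of degree~1.
The obstruction to representing this class by a rational divisor lies in
$\Br(\Q)$, and it vanishes because $C_f$ has points everywhere locally.
Adding fibers of $C_f\to\PP^1$, we obtain a rational divisor whose degree is
whichever of $g$ and $g+1$ is odd.
By Riemann-Roch it is equivalent to an effective divisor,
and one of the closed points in the latter has odd degree.
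\end{proof}

\begin{proof}[Proof of Corollary~\ref{rankzero}]
Apply Theorem~\ref{selmer} with $\Omega_\infty$ the set of negative definite
forms, so that $C_f(\R)=\emptyset$.
If $g$ is even, the real place is the only deficient place.
Lemma~\ref{ps} and~(\ref{dimension}) then give $G\isom\Z/2$, $s=0$ and
$\rank J_f(\Q)=0$.
If $g$ is odd, every Galois-stable divisor class on a real curve of genus $g$
without real points has even degree~\cite[\S2]{grossharris}.
Then $c\notin\Sel_2(J_f)$, so $\Sel_2(J_f)=0$.
\end{proof}

\section{Intersections of two quadrics}

It remains to prove Theorem~\ref{quadrics}, so we assume its hypothesis.
Take $\Omega_\infty$ as in the proof of Theorem~\ref{main}, and keep the
notation of Section~\ref{twisting}.
Implied constants may now depend on $\Primes$.
By Section~\ref{pairing}, for each $f\in\FF'(X)$ the curve $C=C_{d(f)f}$ has a
rational divisor of degree~1.

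\subsection{From divisors to pencils}

The link between divisors of odd degree and linear subspaces of intersections
of two quadrics is developed in~\cite{wang} and~\cite{bgw}.
We give a direct proof of the part that we use.

\begin{lemma}
\label{pencil}
For each $f\in\FF'(X)$ there is a triple $(f,\alpha,V)$, in the sense of
Section~\ref{lattices}, such that $A$ and $B$ are integral on $V$,
$|\det A|\asymp X$, and $A$ and $B$ both vanish on a $g$-dimensional
$\Q$-subspace of $L$.
\end{lemma}

\begin{proof}
Let $\pi:C\to\PP^1$ be the double cover, and let $\iota$ be its involution.
Choose a rational divisor $D$ on $C$ of degree $2g-1$, disjoint from the
Weierstrass points and from $\pi^{-1}(\infty)$.
Let $\rho\in\Q(x)$ have divisor $\pi_\ast D-(2g-1)\infty$ on $\PP^1$.
Put $\delta=\rho(\theta)$ and $\alpha=\delta/f'(\theta)$.

The space $\HH^0(C,D)$ has dimension $g$.
Evaluation at the point $w=(\theta,0)$ embeds it in $L$, since $2g-1<n$.
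For $u,v\in\HH^0(C,D)$ and $j\in\{0,1\}$, consider the differential
	$$\frac{\rho(x)\,u\,(\iota^\ast v)\,x^j\,dx}{f(x,1)}$$
on $C$.
It is regular along $D+\iota D$, and its order at the points above $\infty$
is at least $n-(2g-1)-j-2=1-j\ge0$.
Its only possible poles are simple poles at the conjugates of $w$,
and its residue at $w$ is $2\alpha\theta^ju(w)v(w)$.
By the residue theorem, $A$ and $B$ vanish on the image of $\HH^0(C,D)$.

Let $q\notin S\cup\Primes$ and $K=\Q_q^\nr$.
Take $x_0$ as in Lemma~\ref{ideals}(1).
There is a point $P_0\in C(K)$ above $x_0$.
By Lemma~\ref{local}(2), $D-(2g-1)P_0$ is linearly equivalent to twice a
$K$-rational divisor, which we may take to avoid the Weierstrass points and
$\pi^{-1}(\infty)$.
On divisors avoiding these points, evaluation of $x-\theta$ sends principal
divisors into $K^\ast(L\otimes K)^{\ast2}$, by Weil reciprocity
\cite[\S5]{poonenschaefer}.
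Hence
	$$\delta\in(x_0-\theta)\,K^\ast(L\otimes K)^{\ast2}.$$
By Lemma~\ref{ideals}(1), one of the ideals $\delta\bb$ and $q\delta\bb$ has
even valuation at all primes above $q$, and for almost all $q$ the first one
does.
After multiplying $\rho$ by a rational number, we can therefore use
Lemma~\ref{ideals}(3) to write
	$$\alpha\dd=\bb\,\sss V^{-2},$$
with $\sss$ a product of distinct primes above $S\cup\Primes$.
Since $\bb$ and $\tau\bb$ are integral ideals, $A$ and $B$ are integral on $V$.
Finally, $|\det A|$ is the norm of $\bb\sss$, which is $\asymp X$.
\end{proof}

\subsection{The height of the pencil}

Fix one such triple for each $f\in\FF'(X)$.
By~(\ref{minkowski}), its shape satisfies
$\lambda_1\cdots\lambda_n\asymp X^{1/2}$.

\begin{lemma}
\label{secondcusp}
The number of $f\in\FF'(X)$ whose triple has shape $\lambda$ is
$O((\lambda_1/\lambda_n)^{1/2}X^{n+1})$.
\end{lemma}

\begin{proof}
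Let $\mu_{ij}=\max(1,(\lambda_i\lambda_j)^{-1})$.
Count the Gram matrices of all neighboring bases, using~(\ref{entries}) and
Lemma~\ref{recover}.
This bounds the number in question by a constant times
	$$\frac{1}{\Pi(\lambda)}\prod_{i\le j}\max(1,\lambda_i\lambda_j)^2
	\asymp X^{n+1}\Theta,\qquad\text{where}\quad
	\Theta=\frac{1}{\Pi(\lambda)}\prod_{i,j}\mu_{ij}\ \prod_i\mu_{ii}.$$

Let $1\le i<n$.
The upper left $i\times(n-i)$ blocks of $A$ and $B$ cannot both vanish.
If they did, the span of $e_1,\dots,e_i$ would be the orthogonal complement
for $A$ of the span of $e_1,\dots,e_{n-i}$, and it would be stable under
$\tau$.
So $\lambda_i\lambda_{n-i}\gg1$.
It follows that $\mu_{ij}\ll1$ for $i+j\ge n$, and that
\begin{equation}
\label{mubound}
	\mu_{ij}\ll\lambda_{n-j}/\lambda_i\qquad\text{for $i+j<n$.}
\end{equation}
Therefore
	$$\prod_{i,j}\mu_{ij}\ll\prod_{i<l<n}\frac{\lambda_l}{\lambda_i},
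	\qquad
	\prod_i\mu_{ii}\ll\prod_{i<m}\frac{\lambda_n}{\lambda_i},$$
and so $\Theta\ll\lambda_m/\lambda_n$.
In this estimate the factor $\mu_{1m}$ was bounded by $\lambda_m/\lambda_1$.
We may instead use $\mu_{1m}=\mu_{m1}\ll\lambda_n/\lambda_m$,
which also follows from~(\ref{mubound}).
This gives $\Theta\ll\lambda_1/\lambda_m$.
The geometric mean of the two bounds is $(\lambda_1/\lambda_n)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quadrics}]
There are $O(j^n)$ possible shapes with $\lambda_n/\lambda_1=2^j$,
for $j\ge1$.
Recall that $\#\FF'(X)\ge\epsilon X^{n+1}$.
By Lemma~\ref{secondcusp}, there is a constant $R$ such that at least
$\epsilon X^{n+1}/2$ of these forms have $\lambda_n/\lambda_1\le R$.
For them all the $\lambda_i$ are $\asymp X^{1/(2n)}$, so the entries of $A$ and
$B$ are $O(X^{1/n})$.
By Lemma~\ref{recover}, distinct forms give distinct pairs of matrices.
Each of these defines a smooth complete intersection, because $\det(xA-B)$ is
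separable of degree $n$, and this intersection contains a $\PP^{g-1}_\Q$,
by Lemma~\ref{pencil}.
Thus for every large $Y$, taking $X$ to be a small constant times $Y^n$,
we obtain $\gg Y^{n(n+1)}$ suitable pairs of quadratic forms of height at
most $Y$.
The total number of pairs of height at most $Y$ is $O(Y^{n(n+1)})$.
\end{proof}

\end{document}
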